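# The stable gasket from CLE on Liouville quantum gravity

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the dense phase, Boltzmann planar maps with large faces converge to the $\alpha$-stable gasket, $1<\alpha<3/2$. This space has been expected to correspond to a conformal loop ensemble $\mathrm{CLE}_{\kappa'}$, with $\kappa'=8/(2\alpha-1)$, drawn on a Liouville quantum gravity surface. We construct the gasket as a measurable function of that object. Its metric is determined by the lengths of the faces and the points where they touch, and these data have the same law as for the loops of the CLE. In particular, the self-similar Markov tree obtained by peeling the map, with a fair coin at each branch point, determines all distances.

## Introduction

A critical Boltzmann map with heavy-tailed face degrees has three continuum descriptions. Its graph distance converges to the stable carpet or gasket of Curien, Miermont and Riera [CMR], built from a labelled stable looptree. The perimeters met in a peeling exploration converge to a self-similar Markov tree of Bertoin, Curien and Riera [BCR]. The same tree appears when one explores a conformal loop ensemble (CLE) on an independent Liouville quantum gravity (LQG) surface, as shown by Miller, Sheffield and Werner [MSW].

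These descriptions are expected to be views of a single object; see [BCR, §8.2] and [MY, §1.5]. The difficulty is that the tree records only boundary lengths, whereas the metric comes from labels with no known counterpart in the tree or in the CLE. We resolve this in the dense phase, where large faces touch each other.

### I. The tree determines the metric

We count the edges separating two large faces, and obtain in the limit a measure on the points where faces touch. We call these points *contacts*.

**Informal Result.** *The rescaled map converges jointly with its peeling tree and its contacts. In the limit, the tree determines the face lengths and the contacts, and these determine the metric.*

Removing finitely many edges between large faces cuts the map into independent Boltzmann maps that communicate through finitely many points. This identifies the joint law of contacts and distances. It also shows that, given all the contacts, the metrics of the pieces are independent. We prove that the pieces can be made uniformly small. A geodesic then depends weakly on many independent variables, and Talagrand's inequality forces its length to be deterministic.

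### II. Conformal loop ensembles

Lengths and contacts make sense for a CLE on LQG, and there too they can be read from the exploration tree.

**Informal Result.** *For $\kappa'\in(4,8)$, the loops of a $\mathrm{CLE}_{\kappa'}$ on an LQG disk carry a distance which is a measurable function of the loops and the field. The resulting space is the stable gasket with a boundary. Its faces are the loops, and their perimeters are the quantum lengths.*

The precise statements are Theorems 1.1 and 1.2. We do not treat the dilute phase. We prove that touching points are at distance zero, but not the converse, and we do not study continuity for the Euclidean topology.

### Relation to previous works

Tightness of maps with large faces is due to Le Gall and Miermont [LGM], and uniqueness of the limit to [CMR]. The link between peeling and growth-fragmentations comes from [BBCK] and was strengthened in [BCR]. Together with [MSW], these works match maps and CLE at the level of boundary lengths.

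For the Brownian sphere, the corresponding identification with LQG is the work of Miller and Sheffield [MS]. Miller and Yuan [MY] constructed a conformally covariant metric on non-simple CLE gaskets without a quantum surface, and for $\kappa'=6$ it is the limit of the chemical distance of percolation [DMMY]. The $\mathrm{CLE}_4$ metric of [KKMT] is related to dual maps. The preprint [OAI] on Fortuin–Kasteleyn maps concerns distances in the whole map, where paths may cross loops.

## 1. Peeling trees and main results

We describe the exploration, state the theorems, and collect a few estimates. Throughout,
$$\beta\in(\tfrac12,1),\qquad \alpha=\beta+\tfrac12,\qquad \omega=\beta+1,\qquad \eta=\tfrac1{100}.$$

### 1.1 Boltzmann maps and their exploration

Maps are finite, planar, rooted and bipartite. Each edge has two *sides*, which belong to the contours of its incident faces. A map has weight $\prod_f q_{\deg(f)/2}$, the product being over inner faces. Let $W^{(p)}$ be the total weight of maps whose root face has degree $2p$, and $\mathbb W^{(p)}$ the corresponding probability measure.

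We assume that $\mathbf q$ is admissible, critical and strictly non-generic of type $\beta$, see [Cur, Chapter 5]. Thus there are constants $c_{\mathbf q},\mathsf p>0$ such that, setting
$$h(p)=c_{\mathbf q}^{-p}W^{(p)},\qquad \nu(k)=q_{k+1}c_{\mathbf q}^k\ \ (k\ge0),\qquad \nu(-j)=2h(j-1)/c_{\mathbf q}\ \ (j\ge1),$$
the measure $\nu$ is a probability and
$$\nu(-k)\sim \mathsf p\,k^{-\beta-1},\qquad \nu(k)\sim-\cos(\pi\beta)\,\mathsf p\,k^{-\beta-1}.\tag{1.1}$$
Under $\mathbb W^{(p)}$, the number $V$ of vertices has mean of order $p^\alpha$, and $V/p^\alpha$ converges in law to a variable with a positive density on $(0,\infty)$ [Cur, Proposition 10.4].

Let $M_n$ have law $\mathbb W^{(n)}$. We peel it by layers. A *hole* of half-perimeter $p$ is an integer interval $[R,L]$ of corners, with $L-R=2p$. We call $R$ the *front* and $L$ the *top*. They represent the same corner, the *seam*. Starting from $[0,2n]$, in each hole with $p\ge1$ we reveal what lies behind the side $[R,R+1]$. There are two possibilities.

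- **Discovery.** With probability $\nu(k)h(p+k)/h(p)$, we find a new face of degree $2k+2$. Its other sides occupy $[L,L+2k+1]$, and the hole becomes $[R+1,L+2k+1]$. The *size* of this step is $2k+2$.
- **Split.** For $p_1+p_2=p-1$, with probability $h(p_1)h(p_2)/(c_{\mathbf q}h(p))$ the side is glued to $[y,y+1]$, where $y=R+1+2p_1$. We get two holes $[R+1,y]$ and $[y+1,L]$, whose seams are the ends of the revealed edge. The size is $2+2\min(p_1,p_2)$.

Given the past, the holes are filled with independent Boltzmann maps. The holes with $p=0$ are the vertices of $M_n$. Let $\mathcal T_n$ be the tree of all holes. The *parent* of a face is the face from which it is discovered, and its *depth* is its number of ancestors.

Consider the random walk $(R,L)$ whose steps are $(1,2k+1)$ with probability $\nu(k)$, and $(2j,0)$ and $(1,1-2j)$ with probability $\nu(-j)/2$ each. For a path $\mathbf x$ from $(0,2n)$ whose perimeter stays positive until its last step and which ends at half-perimeter $p\ge0$,
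$$\mathbb P(\text{a line of descent of }\mathcal T_n\text{ follows }\mathbf x)=\mathbb P_{\rm walk}(\mathbf x)\,h(p)/h(n).\tag{1.2}$$

Divide positions by $2n$ and time by a suitable multiple of $n^\beta$. By [BCR, §3.3 and §8.2.1], the perimeter processes along the branches converge in the Skorokhod sense to those of a self-similar Markov tree without drift or killing. In this tree a perimeter $x$ jumps to $x+y$, or splits into the ordered pair $(y,x-y)$, at the respective rates
$$-\cos(\pi\beta)\Big(\frac{x}{y(x+y)}\Big)^{\beta+1}dy\qquad\text{and}\qquad\frac12\Big(\frac{x}{y(x-y)}\Big)^{\beta+1}dy.\tag{1.3}$$
The order of each pair is given by an independent fair coin. We denote this ordered tree by $\mathcal T$. A positive jump adds $y$ to $L$, and a split produces $[R,R+y]$ and $[R+y,L]$. Small steps are negligible by Lemma 1.3(iii) below, so the positions $(R,L)$ converge too. This is what we mean by $\mathcal T_n\to\mathcal T$.

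### 1.2 Statements

Let $f_0$ be the root face and $f_1,f_2,\dots$ the inner faces by decreasing degree, and put $\ell^n_i=\deg(f_i)/2n$. Parametrize the contour of $f_i$ by a copy $\mathbb T_i$ of $\mathbb R/\mathbb Z$, starting from the root if $i=0$ and from an independent uniform *origin* otherwise. Set $\mathbb F=\bigsqcup_i\mathbb T_i$. Lengths on $\mathbb T_i$, such as $|x-y|$, are always multiplied by the length of the face.

Let $D_n$ be the graph distance divided by $\sqrt{2n}$, viewed as a function on $\mathbb F^2$. Writing $x_e,y_e\in\mathbb F$ for the sides of an edge $e$, the *contact measure* is
$$\mu_n=a_n\sum_e\big(\delta_{(x_e,y_e)}+\delta_{(y_e,x_e)}\big),$$
where $a_n\sim c\,n^{\beta-1}$ is defined in Section 3.1. We use coordinatewise convergence for $\ell^n$, locally uniform convergence for $D_n$, and vague convergence off the diagonal for $\mu_n$.

**Theorem 1.1 (The tree determines the gasket).** *The sequence $(\mathcal T_n,\ell^n,\mu_n,D_n)$ converges in law to a limit $(\mathcal T,\ell,\mu,D)$ whose law depends only on $\beta$. Jointly, the rescaled map converges in the Gromov–Hausdorff sense to the completion $\mathcal S$ of $\mathbb F/\{D=0\}$. Let $\mathcal C$ be the support of $\mu$.*

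1. *The pair $(\ell,\mathcal C)$ is a measurable function of $\mathcal T$ and the origins.*
2. *There is a measurable map $\Psi$ such that $D=\Psi(\ell,\mathcal C)$ almost surely. It commutes almost surely with changes of origins.*

The space $\mathcal S$ is the $\alpha$-stable gasket seen from one of its faces, in the precise sense of Proposition 2.3.

Now let $\kappa'=4/\beta\in(4,8)$ and $\gamma=4/\sqrt{\kappa'}$. Take a generalized $\gamma$-quantum disk of boundary length $1$, decorated with an independent $\mathrm{CLE}_{\kappa'}$, as in [MSW]. Lengths are generalized quantum lengths. Let $\ell^\Gamma$ list the length of the boundary and then those of the outermost loops in decreasing order. Parametrize these curves by $\mathbb F$, proportionally to length and from uniform origins.

Let $\mathcal C^\Gamma$ be the set of pairs of distinct parameters representing the same point of the CLE gasket. As in [MY], a double point of a loop counts as two points when the gasket reaches it from two different sides.

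**Theorem 1.2 (The gasket from CLE on LQG).** *The pairs $(\ell^\Gamma,\mathcal C^\Gamma)$ and $(\ell,\mathcal C)$ have the same law. Consequently $D^\Gamma=\Psi(\ell^\Gamma,\mathcal C^\Gamma)$ is a continuous pseudo-metric on the loops which vanishes on $\mathcal C^\Gamma$, is determined by the field and the loops, and does not depend on the origins. The triple $(\ell^\Gamma,\mathcal C^\Gamma,D^\Gamma)$ has the law of $(\ell,\mathcal C,D)$. In particular, the space defined by $D^\Gamma$ is the scaling limit of $M_n$.*

### 1.3 First estimates

Fix $\varepsilon\in(0,1)$. A hole is *active* if it and all its ancestors have half-perimeter at least $\varepsilon n$. A non-active child of an active hole is *frozen*.

**Lemma 1.3.** *There is $\rho<1$ such that the following bounds hold.*

*(i) $\mathbb E\sum_{H}p(H)\le Cn^\omega$, the sum being over all holes, and $\mathbb E\sum_{H\ \rm frozen}p(H)^\omega\le C\varepsilon^{1/2}n^\omega$.*

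*(ii) The mean of $\sum\deg(f)^\omega$ is at most $C\rho^rn^\omega$ over faces of depth larger than $r$, and at most $C\varepsilon^{1/2}n^\omega$ over faces discovered inside frozen holes.*

*(iii) The total size of the steps made in active holes has mean at most $C_\varepsilon n$. For the steps of size at most $\delta n$, the bound is $C_\varepsilon\delta^{1-\beta}n$.*

*Proof.* Put $\phi=1/h$, so that $\phi(p)\asymp p^\omega$. The expected sum of $\phi$ over the children of a hole of half-perimeter $p\ge1$ is
$$\phi(p)\,\nu([-p,\infty))\le\phi(p)-cp.\tag{1.4}$$
Summing gives the first bound in (i). For a frozen hole, $p^\omega\le(\varepsilon n)^{1/2}p^\alpha$. The volumes of the frozen holes add up to $V$, which gives the second bound.

One step contributes at most $C\sum_k(1+k/p)^{-\beta-1}\le Cp$ to the mean of $\sum\deg(f)^\omega$. By (i), all the faces inside a hole therefore contribute at most $Cp^\omega$. This gives the second bound in (ii).

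The sides of a hole have non-decreasing depths from front to top. Let $\mathcal L_r$ be the set of the first holes, along lines of descent, that contain sides but none of depth less than $r$. All their sides have depth exactly $r$. During $cn^\beta$ steps, the walk moves by at most $n/2$ in each coordinate with probability at least $1/2$. By (1.2), the expected sum of $p$ over the holes preceding $\mathcal L_1$ is thus at least $cn^\omega$. Then (1.4) yields $\mathbb E\sum_{\mathcal L_1}\phi\le\rho\,\phi(n)$, uniformly in $n\ge1$. Iterating gives $\mathbb E\sum_{\mathcal L_r}\phi\le\rho^r\phi(n)$. Faces of depth larger than $r$ are discovered inside holes of $\mathcal L_r$, which proves (ii).

Finally, a step has mean size at most $Cp^{1-\beta}$, and sizes below $\delta n$ contribute at most $C(\delta n)^{1-\beta}$. Now use (i) and $p\ge\varepsilon n$. ∎

By (ii), the limiting faces are the positive jumps of $\mathcal T$. In a given hole of $\mathcal T$, the *current arc* of a face is the interval of its positions that have not yet been removed at the front or at the top.

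**Lemma 1.4.** *Almost surely, at every jump of $\mathcal T$, the front lies in the interior of the arc that some face had shortly before. Every split lands in the interior of a current arc. Each jump thus glues two points of $\mathbb F$, and all these points are distinct.*

*Proof.* By (1.2), along a branch $(R,L)$ is locally absolutely continuous with respect to two independent driftless $\beta$-stable processes, with $R$ increasing. Since $L$ is the sum of its jumps, the open current arcs cover Lebesgue-almost all of each hole. The landing position of a split has a density, so it lies in such an arc.

For $s<t$, the variable $R_t-R_s$ has a density given the past at time $s$. When $s$ is close to $t$, the top stays above $R_t$ during $[s,t]$. So the claim about the front holds almost surely for almost every $t$, and hence at all jump times by the compensation formula.

A point that has been glued is never again interior to an arc, and $R$ is strictly increasing. This gives distinctness. ∎

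**Comments and bibliographical notes.** Peeling by layers in this setting is due to Budd and Curien [BC]. The superharmonic function $1/h$ is modelled on the one used for parking in [BCR, §8.3]. Part (ii) is a scale-by-scale counterpart of Kammerer's logarithmic bound on the dual diameter [Kam].

## 2. The gasket seen from a face

This section transfers the results of [CMR] to maps with a boundary and derives the metric estimates that we need.

### 2.1 Cutting along edges

A *skeleton* is a finite sequence $K$ of edges whose duals form a connected graph containing $f_0$. Suppose that it has $k$ edges and meets $m$ inner faces, of half-degrees $d_1,\dots,d_m$. Deleting these edges leaves $k-m+1$ components, called *pieces*. The boundary of a piece is a cycle of arcs of the faces of $K$.

Prescribe the planar structure of $K$, the degrees and the positions of the marked sides. These determine the half-perimeters $p_j$ of the pieces, which must be integers. The Boltzmann weight factorizes, so such a skeleton occurs with probability
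$$c_{\mathbf q}^{\,m-k}\ \prod_{i\le m}\nu(d_i-1)\ \frac{\prod_jh(p_j)}{h(n)},\tag{2.1}$$
and its pieces are then independent with laws $\mathbb W^{(p_j)}$. Distances in $M_n$ are obtained by concatenating paths in the pieces through the edges of $K$.

In particular, two boundary sides at cyclic distance $d$ are glued with probability at most $Cd^{-\beta-1}$. Let $N(I,J)$ count the edges between two disjoint boundary arcs $I$ and $J$, where $I$ has $|I|$ sides. Then
$$\mathbb E\,N(I,J)\le C|I|^{1-\beta},\qquad \mathbb E\,N(I,J)^k\le k!\,\big(C|I|^{1-\beta}\big)^{k-1}\,\mathbb E\,N(I,J).\tag{2.2}$$
The first bound follows by summation. For the second, note that these edges are nested. Given one of them, the next ones join two disjoint arcs of a Boltzmann piece, to which the first bound applies.

### 2.2 Regularity of faces

The following estimate is proved in the Appendix.

**Lemma 2.1.** *Let $v_i$ be the boundary corners under $\mathbb W^{(p)}$. For every $\lambda\ge1$ we have $\mathbb E[d(v_i,v_j)^\lambda]\le C_\lambda|i-j|^{\lambda/2}$, uniformly in $p$.*

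By Kolmogorov's chaining argument, a boundary arc $I$ satisfies
$$\mathbb E[\operatorname{diam}(I)^\lambda]\le C_\lambda|I|^{\lambda/2},\qquad \lambda>2.\tag{2.3}$$

Let $A_f$ be the Hölder constant of order $\frac12-\eta$ of $D_n$ along the corners of a face $f$. When $f$ is discovered, its corners form an arc of the boundary of a Boltzmann hole. The same chaining argument with $\lambda=\omega/\eta$ bounds the conditional mean of $A_f^\lambda$ by $C(\deg(f)/n)^\omega$. Lemma 1.3(ii) then shows that
$$\sup_fA_f\ \text{ is tight.}\tag{2.4}$$

### 2.3 Convergence

Let $X$ be the normalized excursion of a spectrally positive $\alpha$-stable process, $\Delta_t$ its jumps, and $Z$ the label process of [LGM]. The gasket $\mathcal S_\alpha$ is the quotient of $[0,1]$ by a pseudo-metric $D^*$ built from $(X,Z)$. Its volume measure is the image of Lebesgue measure. Each jump time $t$ gives a face of length $\Delta_t$, parametrized by
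$$\mathrm f_t(s)=\inf\{u\ge t:X_u=X_t-s\Delta_t\},\qquad s\in[0,1].$$

**Theorem 2.2 ([CMR], [LGM]).** *(a) Condition a Boltzmann map to have $N$ vertices, and code it by a labelled mobile. After rescaling, the Łukasiewicz path, the label process and the graph distance between vertices listed in coding order converge jointly to $(X,Z,D^*)$. The convergence of the distance is uniform.*

*(b) The pseudo-metric $D^*$ vanishes on pairs identified in the looptree coded by $X$, and $D^*(s,t)\le Z_s+Z_t-2\min_{[s,t]}Z$. The process $Z$ is Hölder continuous of every order less than $1/(2\alpha)$.*

*(c) For every $\zeta>0$, almost surely there is $C$ such that every ball of radius $r$ has volume at most $Cr^{2\alpha-\zeta}$.*

The convergence in (a) extends to the contours of the largest faces. Indeed, a face of degree $2k$ is a black vertex of the mobile, and its $k$ white neighbours are the corners at which the label goes down. These corners are asymptotically evenly spaced along the contour. The $j$-th one is visited when the Łukasiewicz path has gone down by $j$ after the corresponding jump. A limit point $u$ of such times satisfies $X_u=\inf_{[t,u]}X=X_t-s\Delta_t$, so it is at distance zero from $\mathrm f_t(s)$.

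For a face $f$ of length $|f|$, write $\mathcal S^f_\alpha$ for the gasket rooted at a uniform point of $f$, with lengths divided by $|f|$ and distances by $|f|^{1/2}$.

**Proposition 2.3.** *The pair $(\ell^n,D_n)$ converges in law to some $(\ell,D)$, jointly with the Gromov–Hausdorff convergence of the map to $\mathcal S$. There is a positive function $g$ such that, for every functional $F\ge0$ of the space and its parametrized faces,*
$$\mathbb E[F(\mathcal S)]=\mathbb E\Big[\sum_fg(|f|)\,F(\mathcal S_\alpha^f)\Big].\tag{2.5}$$

*Proof.* We first randomize the perimeter. Let $\varpi\ge0$ be continuous with compact support in $(0,\infty)$. Choose $p$ with probability proportional to $\varpi(p/n)$, and then a map with law $\mathbb W^{(p)}$.

Given $V=N$, this is the map of Theorem 2.2 re-rooted at a side. The side is chosen with bias $\varpi(p/n)/(q_pW^{(p)}|E|)$, where $2p$ is the degree of its face and $|E|$ is the number of edges. Here $q_pW^{(p)}\sim cp^{-2\beta-2}$, while $N/|E|$ is bounded and converges in probability to a positive constant.

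Condition further on there being at most $m$ faces with $\varpi(p/n)>0$. The normalized total bias is then bounded, so the conditional law converges whenever $N/n^\alpha$ converges in $(0,\infty)$. The law of $V/n^\alpha$ converges, and by Lemma 1.3(ii) the extra conditioning has probability close to one for large $m$. Hence the randomized model converges, to a law of the form (2.5). Faces are dense in the limit because jump times are dense.

We now remove the randomization. Take $\varpi$ supported in $[1,2]$ and $\theta$ small. An edge with both sides on $f_0$ cuts off a smaller piece, of half-perimeter $j$. Let $Y$ be the sum of $\varpi(j/\theta n)$ over these edges. By (2.1), $\mathbb EY\asymp n^{1-\beta}\theta^{-\beta}$.

In $\mathbb E Y^2$, pairs of disjoint pieces contribute at most $(1+C\theta+o(1))(\mathbb EY)^2$, by (2.1). Nested or equal pairs contribute at most $C(\theta n)^{1-\beta}\mathbb EY$, by (2.2). Thus $\limsup_n\operatorname{Var}(Y)/(\mathbb EY)^2\le C\theta$, and biasing by $Y$ changes the law of $M_n$ by $O(\sqrt\theta)$ in total variation.

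Under the biased law, the map consists of two Boltzmann maps of half-perimeters $n-1-j$ and $j$, joined by an edge. Each of them has a randomized perimeter as above, so each converges. The smaller one has diameter $O(\sqrt{\theta n})$ and face degrees $O(\theta n)$ in probability. Attaching it moves the boundary parameters by $O(\theta)$, which is harmless by (2.4). Letting $\theta\to0$ shows that the laws for fixed perimeter form a Cauchy sequence. Their limit is also the limit of the randomized model, which gives (2.5). ∎

### 2.4 Arcs near a point

**Lemma 2.4.** *Put $r=\varepsilon^{1/2-2\eta}$. Almost surely, for all small $\varepsilon$, the following holds in $\mathcal S$. In any family of arcs of faces with disjoint interiors and lengths in $[\varepsilon,2\varepsilon]$, at most $\varepsilon^{-10\eta}$ arcs meet a given ball of radius $3r$.*

*Proof.* By (2.5) we may work in $\mathcal S_\alpha$, since constant factors will be absorbed in the exponents. Put $\varepsilon'=\varepsilon/3$. Call *marks* the times $\mathrm f_t(k\varepsilon'/\Delta_t)$, for integers $k\ge0$ with $(k+1)\varepsilon'\le\Delta_t$. Each arc contains a mark in its interior, and has diameter at most $r$ by (2.4).

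Divide $[0,1]$ into windows of length about $\varepsilon^{\alpha+\eta}$. For small $\varepsilon$, in each window $X$ has at most $\varepsilon^{-\eta}$ jumps of size at least $\varepsilon'$, and it never decreases by $\varepsilon'$. For the unconditioned process this follows from the Borel–Cantelli lemma, using Poisson tails and the absence of negative jumps. It passes to the excursion through the Vervaat transform.

A face therefore has at most one mark in a window. Suppose that two faces with jump times $t<t'$ have marks $u$ and $u'$ in the same window. If $t'\le u$, then $X_u\le X_{t'-}$, whereas $X\ge X_{t'-}+\varepsilon'$ on $[t',u']$. So $X$ would decrease by $\varepsilon'$ between $u'$ and $u$, which is excluded. Hence $u<t'\le u'$, and $t'$ lies in the window. Each window thus contains at most $1+\varepsilon^{-\eta}$ marks.

By Theorem 2.2(b), each window has diameter at most $r$. The windows containing the relevant marks lie in a ball of radius $5r$. By (c), this ball has volume at most $Cr^{2\alpha-\eta}\le C\varepsilon^{\alpha-7\eta}$. There are at most $C\varepsilon^{-8\eta}$ such windows, and the result follows. ∎

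## 3. Contacts

We show that the contact measure is a function of the tree. We then identify its joint limit with the distance.

### 3.1 Reading the contacts from the tree

The boundary sides $[a-1,a]$ and $[2n-b,2n-b+1]$ are glued exactly when a line of descent reaches $(a,2n-b)$ at a strict descending ladder time of $L$. Comparing (1.2) with the split probability, we find that the walk has a ladder time at displacement $(a,-b)$ with probability $\frac12\nu(-(a+b)/2)$, for $a+b$ even.

Summing over $a$ and $b$, the renewal function of the ladder heights is equivalent to a constant times $\mathsf p\,x^{1-\beta}$. By Karamata's theorem [BGT, §8.6], their tail satisfies $\overline F(x)\sim c\,x^{\beta-1}/\mathsf p$, with $c$ depending only on $\beta$. We set $a_n=\overline F(2n)$.

Write $\Lambda_n$ and $\Lambda$ for the restrictions of $\mu_n$ and $\mu$ to the root face.

**Proposition 3.1.** *The triple $(\mathcal T_n,\ell^n,\mu_n)$ converges in law to $(\mathcal T,\ell,\mu)$, where $(\ell,\mu)$ is a function of $\mathcal T$ and the origins. Moreover:*

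*(a) Follow the line of descent containing a given position $b\in(0,1)$. On $\{0<s<b<t<1\}$, the support of $\Lambda$ is the closure of $\{(R_u,L_u):L_u=\inf_{[0,u]}L\}$. The contacts between two faces are obtained in the same way in the hole created by the discovery of the later one.*

*(b) The measure $\mu$ is a measurable function of $(\ell,\mathcal C)$.*

*(c) Every jump of $\mathcal T$ glues a pair that belongs to $\mathcal C$.*

*(d) Join $i$ and $j$ when $\mu(\mathbb T_i\times\mathbb T_j)>0$. This graph is connected, and the maximal length of a face at graph distance $k$ from $0$ decays exponentially in $k$, almost surely.*

*Proof.* Fix closed intervals $I\subset[0,b)$ and $J\subset(b,1]$, and follow the line of descent containing $2nb$. The edges counted by $\Lambda_n(I\times J)$ correspond to the ladder times at which $(R,L)/2n\in I\times J$. These ladder times are consecutive. Let $G_n^\zeta$ count those whose ladder height increment exceeds $2\zeta n$.

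For the walk, the increments are i.i.d. By Doob's inequality, the number of large increments among the first $k$ differs from $k\overline F(2\zeta n)$ by $O(\sqrt{B\zeta^{\beta-1}})$ in probability, uniformly over $k\le Bn^{1-\beta}$.

Until the last relevant ladder time, the perimeter is at least $cn$. By (1.2), the line of descent then has a bounded density with respect to the walk. By (2.2), it has $O(n^{1-\beta})$ ladder times in probability during this period. Since $\overline F(2\zeta n)/a_n\to\zeta^{\beta-1}$, we obtain for every $\delta>0$
$$\lim_{\zeta\to0}\limsup_{n\to\infty}\mathbb P\big(|\Lambda_n(I\times J)-\zeta^{1-\beta}G_n^\zeta|>\delta\big)=0.$$

Jointly with $\mathcal T_n$, the variable $G_n^\zeta$ converges to the corresponding number $G^\zeta$ of jumps of the running infimum of $L$. Hence $\Lambda_n(I\times J)$ converges to
$$\Lambda(I\times J)=\lim_{\zeta\to0}\zeta^{1-\beta}G^\zeta,\tag{3.1}$$
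the limit being in probability. The ladder height process of the limiting stable process is a stable subordinator of index $1-\beta$. So $\Lambda$ is the image under $(R,L)$ of the local time of $L$ at its infimum. This identifies its support, and shows that it charges every neighbourhood of the seam.

Now consider two faces, possibly equal. They share no edge unless they are discovered on the same line of descent. In that case, all their common edges except at most one join their current arcs in the hole created by the later discovery. This hole has a macroscopic perimeter and a Boltzmann filling, so the preceding argument applies to it. When the two arcs are adjacent, (2.2) shows that the mass near their common end is uniformly small. This proves the convergence and (a).

Up to a bounded error, $G^\zeta$ is the number of gaps longer than $\zeta$ in the set of points of $J$ that are in contact with $I$. The law of $\Lambda$ is invariant under rotations, so (3.1) also holds with gaps counted on $I$. Applying this in the holes expresses $\mu(I\times J)$ in terms of $(\ell,\mathcal C)$ for any two disjoint closed arcs. This is (b).

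By Lemma 1.4, the seam of a hole created by a jump is flanked by arcs ending at the two glued points. The contact measure of that hole charges every neighbourhood of the seam, which proves (c).

In particular, every face is joined to its parent. Lemma 1.3(ii) and Fatou's lemma show that depths are finite in the limit, and that $\sum\ell_i^\omega$ over graph distances larger than $k$ has mean at most $C\rho^k$. The Borel–Cantelli lemma gives (d). ∎

### 3.2 Contacts and distances together

**Proposition 3.2.** *The triple $(\ell^n,\mu_n,D_n)$ converges in law. The limit depends only on $\beta$, and $D$ vanishes on $\mathcal C$.*

*Proof.* The sequence is tight, and $D$ vanishes on $\mathcal C$ in any subsequential limit. We identify the limit in two steps.

*Step 1: the root face.* Let $F$ be bounded and continuous, and let $I_1,J_1,\dots,I_k,J_k$ be pairwise disjoint closed arcs of $\mathbb T_0$. Expand
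$$\mathbb E\Big[F(\ell^n,D_n)\prod_{a\le k}\Lambda_n(I_a\times J_a)\Big]$$
using (2.1) with $m=0$. There are of order $n^{2k}$ terms, each of weight of order $a_n^k\,n^{-k(\beta+1)}\asymp n^{-2k}$. All pieces have macroscopic perimeters. The pair $(\ell^n,D_n)$ is obtained by gluing the corresponding data of the pieces at finitely many points, which is a continuous operation. By (1.1) and Proposition 2.3, the expansion is a convergent Riemann sum.

By (2.2), the products are uniformly integrable. So for any subsequential limit, the measure $\mathbb E[F\,\Lambda^{\otimes k}]$ is determined on tuples with distinct endpoints.

The case $k=2$ of (2.2), summed over a fine partition of $I$, shows that the marginals of $\Lambda$ have no atoms away from the diagonal. The remaining tuples are therefore negligible, and all joint moments are determined. The masses $\Lambda(I\times J)$ have exponential moments, again by (2.2). Hence $(\ell^n,\Lambda_n,D_n)$ converges in law.

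*Step 2: all faces.* Let $\mathfrak t$ be a tree on a finite set $U\ni0$ of indices, and set
$$w_{\mathfrak t}=\prod_{\{i,j\}\in\mathfrak t}\mu(\mathbb T_i\times\mathbb T_j).$$
The discrete version of $w_{\mathfrak t}$ counts skeletons of shape $\mathfrak t$, and such a skeleton has a single piece. Let $\mu^U$ be the restriction of $\mu$ to pairs of faces in $U$. The triple $(\ell,\mu^U,D)$ is an almost everywhere continuous function of the degrees, the marked positions, and the data $(\ell,\Lambda,D)$ of that piece. The same is true of the event that the faces have the ranks prescribed by $U$.

Take $G(\ell,\mu^U,D)$ bounded and continuous. Assume that it vanishes unless $w_{\mathfrak t}$ is bounded and the lengths indexed by $U$ lie in a compact subset of $(0,\infty)$. By (2.1) and Step 1, the discrete version of $\mathbb E[w_{\mathfrak t}G]$ is again a convergent Riemann sum. This determines the law of $(\ell,\mu^U,D)$ on $\{w_{\mathfrak t}>0\}$.

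A finite intersection of such events is an event of $\mu^{U'}$ contained in some $\{w_{\mathfrak t'}>0\}$, where $U'$ is the union of the vertex sets. By inclusion–exclusion, the law of $(\ell,\mu^{\{0,\dots,N\}},D)$ is determined on finite unions of these events with $U\supset\{0,\dots,N\}$. By Proposition 3.1(d), their countable union has probability one.

Finally, $c_{\mathbf q}$ cancels in (2.1), and the factor $\mathsf p^k$ is cancelled by $a_n^k$. So the limit depends only on $\beta$. ∎

In the limit, a *skeleton* is a finite sequence of points of $\mathcal C$ with distinct endpoints that connects its faces to the root face. The boundary of each piece is the cycle of arcs defined as in the discrete setting.

**Proposition 3.3 (Independence of the pieces).** *Let $K$ be a random skeleton. Assume that its conditional law given $(\ell,\mu,D)$ depends only on $(\ell,\mu)$ and is absolutely continuous with respect to $\sum_k\mu^{\otimes k}$. On an extension of the probability space, the pieces carry pseudo-metrics $D^j$ which are conditionally independent given $(\ell,\mu,K)$, and $D$ is obtained by gluing them at the points of $K$.*

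*Proof.* Use (2.1) as in the preceding proof, with test functions vanishing unless the endpoints are separated, the relevant lengths stay in a compact set, and the relevant contact masses are bounded. Proposition 3.2 applies to each piece. Contacts close to the junctions have uniformly small mass by (2.2).

We obtain the following description of the measure $\mathbb P\otimes\mu^{\otimes k}$ on skeletons. Given the structure of $K$, its face lengths and its marked positions, the pieces $(\ell^j,\mu^j,D^j)$ are independent rescaled copies of $(\ell,\mu,D)$. The whole object is their gluing.

Thus $(\ell,\mu,K)$ is a function of the data of the skeleton and the pairs $(\ell^j,\mu^j)$. The converse also holds. By Proposition 3.1(d), a face outside $K$ is linked by a chain of contacts to the boundary of its piece, and of no other piece.

Conditioning on $(\ell,\mu,K)$ therefore amounts to conditioning each piece on its own $(\ell^j,\mu^j)$. This preserves independence, as does a change of density depending only on $(\ell,\mu,K)$. ∎

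## 4. Cutting into small pieces

We prove that finitely many contacts suffice to cut the gasket finely.

Consider the unordered pairs of disjoint closed dyadic arcs of generation $N$ on the faces $0,\dots,N$. For each pair with $\mu(I\times J)>0$, sample an independent point from the normalized restriction of $\mu$ to $I\times J$. Let $K^N$ consist of the sampled points that are connected to the root face. This skeleton satisfies the assumptions of Proposition 3.3. By Proposition 3.1(d), it meets any given face when $N$ is large.

**Proposition 4.1.** *The maximal $D$-diameter of the boundary of a piece of $K^N$ tends to $0$ in probability as $N\to\infty$.*

*Proof.* Fix $r>0$. Call an event *likely* if the parameter being chosen makes its probability as close to one as we wish, for all large $n$.

*Step 1: choice of parameters.* By Proposition 2.3, choose $m$ so that it is likely that every vertex is within $r\sqrt n$ of $f_0\cup\dots\cup f_m$.

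Next choose $\varepsilon$. By Lemma 1.3(ii), it is likely that these faces are discovered in active holes. By Lemma 1.3(i) and (2.3) with $\lambda=2\omega$, it is likely that the boundary of every frozen hole has diameter at most $r\sqrt n$. Each vertex is then within $2r\sqrt n$ of the seam of the frozen hole containing it.

Choose $B$ so that it is likely that the steps in active holes have total size at most $Bn$. Put $B'=1+(B+2)/\varepsilon$ and $r'=r/B'$. We claim that for small $\theta<\varepsilon/10$, the following event is likely:

> $(\ast)$ In every active hole, the corners within $\theta n$ positions of the seam form a set of diameter at most $r'\sqrt n$.

To see this, declare the initial hole a *checkpoint*. Declare an active hole a checkpoint when the total size of the steps since the last checkpoint on its line of descent exceeds $\theta n$. If a split has two active children, both are checkpoints. By Lemma 1.3(iii), the mean number of checkpoints is at most $C_\varepsilon/\theta$.

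Each checkpoint has a Boltzmann filling. By (2.3) with $\lambda=4$, its corners within $3\theta n$ positions of the seam have diameter larger than $r'\sqrt n/2$ with probability at most $C\theta^2/r'^4$. It is thus likely that this never happens.

In any active hole, a corner near the seam is either one of these corners of the last checkpoint, or lies on a face of degree at most $\theta n$ attached to one of them. Such faces have uniformly small diameters by (2.4). This proves the claim.

Finally, call a split in an active hole *selected* if its size exceeds $\delta n$. By Lemma 1.3(iii), choose $\delta<\varepsilon$ so that it is likely that the unselected splits in active holes have total size at most $\theta n$.

*Step 2: a discrete skeleton.* Let $K_n^*$ consist of the selected splits, together with the discovery edges of their incident faces, of $f_1,\dots,f_m$, and of all ancestors of these faces.

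The smaller child of an unselected split is frozen. Call all the other frozen holes *terminal*. The lines of descent of two terminal holes separate at a selected split. Its edge and the ancestral discovery edges contain a dual cycle separating the two holes. So each piece of $K_n^*$ contains at most one terminal hole.

We show that every vertex is close to a terminal hole in its own piece. Suppose that the frozen hole containing the vertex is not terminal. It is then the smaller child of an unselected split, and we put a token on the seam of the other child.

Move the token down the tree. At each step it stays on its corner and follows the child containing that corner. There is one exception: if this child is the smaller child of an unselected split, the token jumps to the seam of the other child. It stops on reaching a terminal hole. Every jump can be realized by a path avoiding $K_n^*$, so the token stays in the piece of the original vertex.

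Record the position of the token, counting the seam as the top. This position changes in only two ways:

- an unselected split removes the top part of the hole, and the token *descends* to the new top;
- the front reaches or passes the token, which is then *lifted* to the top.

Treat the initial placement as a lift. All descents together cover at most $\theta n$ positions. Between two lifts, the token therefore stays among the top $\theta n$ corners of the hole in which it was last lifted. By $(\ast)$ it moves by at most $r'\sqrt n$ during this time. A later lift changes the vertex only if the token lies in a small front child, and then by at most $r'\sqrt n$, again by $(\ast)$.

Just after a lift in an active hole, the token is at least $2\varepsilon n$ positions above the front. The front must therefore advance by at least $\varepsilon n$ before the next lift. Since $R$ is non-decreasing and $R\le L\le(B+2)n$, there are at most $B'$ lifts.

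The total displacement of the token is thus at most $2r\sqrt n$. Every vertex lies within $5r\sqrt n+1$ of the seam of the terminal hole of its piece. So each piece of $K_n^*$ has diameter at most $11r\sqrt n$.

*Step 3: passage to the limit.* Along a subsequence, couple the maps so that $(\mathcal T_n,\ell^n,\mu_n,D_n)$ converges almost surely. Take $\varepsilon$ and $\delta$ outside a countable exceptional set. With probability close to one, the likely events hold for infinitely many $n$.

By Lemma 1.4 and Proposition 3.1(c), $K_n^*$ converges to a finite set $K^*$ of points of $\mathcal C$ with distinct endpoints. For large $N$, the skeleton $K^N$ contains a skeleton $K'$ arbitrarily close to $K^*$, whose endpoints are in the same cyclic orders.

Approximate the points of $K^N$ by edges of $M_n$. By (2.4), the boundaries of the pieces of $K'$ are then close to those of $K_n^*$, and have diameter at most $12r\sqrt n$. Since $K'$ meets $f_0,\dots,f_m$, every vertex of one of its pieces is within $r\sqrt n$ of the boundary of that piece. Each piece of $K^N$ is contained in a piece of $K'$, so its diameter is at most $14r\sqrt n$. Letting $n\to\infty$ concludes the proof. ∎

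## 5. Concentration of distances

We now prove Theorem 1.1, using Talagrand's inequality [Tal, Theorem 4.1.1] in the following form. Let $A,B$ be measurable subsets of a finite product of probability spaces. Suppose that each point of $A$ has a set of at most $Q$ coordinates such that every point of $B$ differs from it in at least $s$ of these coordinates. Then
$$\mathbb P(A)\,\mathbb P(B)\le\exp(-s^2/4Q).\tag{5.1}$$

**Proposition 5.1.** *For fixed $x,y\in\mathbb F$, the variable $D(x,y)$ is almost surely a function of $(\ell,\mu)$.*

*Proof.* Let $\varepsilon$ be small and $r=\varepsilon^{1/2-2\eta}$. Divide each face of length at least $\varepsilon$ into arcs with lengths in $[\varepsilon,2\varepsilon]$.

For each inner face, choose measurably a contact with a face closer to the root in the graph of Proposition 3.1(d). From $z\in\mathbb F$, follow these contacts until reaching a face of length at least $\varepsilon$. Call the point of arrival $\pi(z)$, with $\pi(z)=z$ if $z$ already lies on such a face. The arcs and the map $\pi$ depend only on $(\ell,\mu)$.

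The faces crossed are at distinct graph distances from the root, and $D$ vanishes on contacts. By (2.4) and Proposition 3.1(d), for some $\rho_1<1$ and a random finite $C$,
$$\sup_zD(z,\pi(z))\le C\sum_{k\ge0}\min(\varepsilon,\rho_1^k)^{1/2-\eta}\le C'\varepsilon^{1/2-\eta}\log(1/\varepsilon).$$

Let $K=K^N$, and let $\mathcal E$ be the event that:

- every arc, and the boundary of every piece, has diameter at most $r$;
- $D(z,\pi(z))\le r$ for every $z$;
- every ball of radius $3r$ meets at most $\varepsilon^{-10\eta}$ arcs;
- $x$ and $y$ lie on faces of $K$.

By the last display, (2.4), Lemma 2.4 and Proposition 4.1, we may choose $N=N(\varepsilon)$ so that $\mathbb P(\mathcal E)\to1$ as $\varepsilon\to0$.

Condition on $\mathcal G=\sigma(\ell,\mu,K)$. Choose a boundary point $z$ of each piece, and group the pieces according to the arc containing $\pi(z)$. By Proposition 3.3, the families of metrics of the different groups are independent. They will be the coordinates in (5.1). On $\mathcal E$, the boundary points of a group lie within $2r$ of its arc, so they form a set of diameter at most $5r$.

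Fix $0<a<b$ and set
$$A=\mathcal E\cap\{D(x,y)\le a\},\qquad B=\mathcal E\cap\{D(x,y)\ge b\}.$$
Take a configuration in $A$. Its distance $D(x,y)$ is realized by a finite chain $x=z_0,\dots,z_k=y$, where each link joins two boundary points of one piece and has its length in that piece.

By optimality, the points $z_i$ are covered by at most $a/r+1$ balls of radius $r$. The arc of any group used by the chain meets one of the concentric balls of radius $3r$. So the chain uses at most
$$Q=(a/r+1)\,\varepsilon^{-10\eta}$$
groups.

Now take any configuration in $B$ and follow the same chain. Whenever the chain enters a group on which the two configurations differ, go directly to its last exit from that group. In the second configuration this costs at most $5r$, and the remaining links keep their lengths. The configurations must therefore differ on at least $(b-a)/5r$ of the groups used. By (5.1),
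$$\mathbb P(A\mid\mathcal G)\,\mathbb P(B\mid\mathcal G)\le\exp\Big(-\frac{(b-a)^2}{100\,r^2Q}\Big).$$

The right-hand side tends to $0$, because $r^2Q=O(\varepsilon^{1/2-12\eta})$. Moreover, $K$ and $D$ are conditionally independent given $(\ell,\mu)$. Letting $\varepsilon\to0$, we obtain
$$\mathbb P\big(D(x,y)\le a\mid\ell,\mu\big)\ \mathbb P\big(D(x,y)\ge b\mid\ell,\mu\big)=0\quad\text{a.s.}$$
This holds for all rational $0<a<b$, so the conditional law of $D(x,y)$ is a point mass. ∎

*Proof of Theorem 1.1.* By continuity, Proposition 5.1 and Proposition 3.1(b), we have $D=\Psi(\ell,\mathcal C)$ for a measurable map $\Psi$. This map is determined almost surely by the limit law in Proposition 3.2. That law is invariant under rotations of the circles $\mathbb T_i$, so $\Psi$ commutes almost surely with them.

The sequence $(\mathcal T_n,\ell^n,\mu_n,D_n)$ is tight. In any subsequential limit, $(\ell,\mu)$ is the function of $\mathcal T$ and the origins given by Proposition 3.1, and $D=\Psi(\ell,\mathcal C)$. The limit law is therefore unique. The Gromov–Hausdorff convergence is part of Proposition 2.3. ∎

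**Comments and bibliographical notes.** The principle that conditional independence and small influences make a metric deterministic was used for the LQG metric by Gwynne and Miller [GM], through the Efron–Stein inequality. It belongs to the same circle of ideas as [MY]. Using (5.1) along a geodesic follows Talagrand's treatment of first passage percolation. It lets us work with almost sure estimates and discard the complement of $\mathcal E$.

## 6. The conformal loop ensemble

It remains to compare the contacts of the tree with those of the CLE. We use the exploration of [MSW] in the case where all loops have the same colour. It starts from a boundary-typical point, moves along the boundary, and discovers each loop when it first touches it. In our notation their result reads as follows.

**Theorem 6.1 ([MSW, Theorem 5.1 and Section 5]).** *During this exploration, the boundary length of the unexplored surface changes only by jumps. When a loop is discovered, its length is added behind the current point. The surface may also split at the current point into two surfaces. Up to a linear change of time, these events occur at the rates (1.3). Given the lengths, the resulting surfaces are independent CLE-decorated generalized quantum disks, marked at the current point.*

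Continuing in every surface from its marked point discovers all outermost loops [She, MSW].

*Proof of Theorem 1.2.* By Theorem 6.1, the branching exploration defines a tree with the law of $\mathcal T$. Its positive jumps are the loops. Boundary length is additive along arcs, so its positions $(R,L)$ are the length parameters on the boundary and the loops.

Consider two loops, possibly equal, counting the boundary as the first loop. If they touch, they do so in the generalized disk that remains just after the later one is discovered. Their contacts are the pairs of points of their current arcs that coincide in this disk, that is, its pinch points between these arcs, possibly including the marked point.

Fix a target $b$ on the boundary of this disk. The marked point and $b$ divide the boundary into two arcs, and the exploration towards $b$ runs along the first one. It visits every pinch point separating the marked point from $b$. It is at such a point exactly when it also lies on the second arc. This happens exactly when no newly discovered loop remains on the boundary behind it, which means that $L$ equals its running infimum.

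Letting $b$ range over a countable dense set gives all pinch points. This is the rule of Proposition 3.1(a). Hence $(\ell^\Gamma,\mathcal C^\Gamma)$ is the same function of the tree and the origins as $(\ell,\mathcal C)$, and the two pairs have the same law.

The pair $(\ell^\Gamma,\mathcal C^\Gamma)$ is defined from the field, the loops and the origins, without reference to an exploration. The remaining assertions follow from Theorem 1.1. ∎

**Comments and bibliographical notes.** The definition extends to any boundary length by letting distances scale as the square root of lengths. Proposition 3.3 then says that $D^\Gamma$ is local: after cutting at finitely many typical contacts, it is the gluing of the metrics that $\Psi$ assigns to the pieces.

For $\beta\ge1$, large faces no longer touch and the sizes of small steps are not summable. The case of the stable carpet therefore needs a different substitute for the contacts, and we leave it open.

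## Appendix: distances along the boundary

*Proof of Lemma 2.1.* We may take $\lambda$ to be an integer. Put $k=|i-j|\ge1$. We first work under the pointed law $\mathbb W^{(p)}_\bullet$, which is $\mathbb W^{(p)}$ biased by $V$, with a uniform marked vertex.

We use the Bouttier–Di Francesco–Guitter coding for maps with a boundary, see [BM]. Up to an additive constant, the distances from the marked vertex to the boundary corners form a uniform bridge $b$ with $2p$ steps $\pm1$. The rest of the map is coded by $p$ i.i.d. labelled mobiles, attached to the down-steps and independent of $b$.

Let $Y$ be the difference between the root label and the minimal label of a mobile. By the invariance principle for forests of mobiles [LGM, Theorem 1], the maximum of $k$ independent copies of $Y$ is $O(\sqrt k)$ in probability. It follows that $\mathbb P(Y>y)\le Cy^{-2}$.

Following geodesics towards the marked vertex until they merge gives
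$$d(v_i,v_j)\le C\big(1+\operatorname{osc}_{[i,j]}b+\max Y\big),$$
where the maximum is over the mobiles attached between $i$ and $j$.

Remove the $\lambda$ steps carrying the largest values of $Y$. Each of them is a boundary edge and can be crossed at cost one. Applying the bound on the remaining intervals, we get
$$d(v_i,v_j)\le C_\lambda\big(1+\operatorname{osc}_{[i,j]}b+Y_{(\lambda+1)}\big),$$
where $Y_{(\lambda+1)}$ is the next largest value. It satisfies $\mathbb P(Y_{(\lambda+1)}>y)\le(Ck/y^2)^{\lambda+1}$. With the usual moment bound for the bridge, this yields $\mathbb E_\bullet[d(v_i,v_j)^{2\lambda}]\le C_\lambda k^\lambda$.

The number of vertices of a mobile has a tail of order $x^{-1/\alpha}$ [LGM]. So $\mathbb P_\bullet(V\le x)\le\exp(-cp\,x^{-1/\alpha})$ for $x\ge1$, and $\mathbb E_\bullet[V^{-2}]\le Cp^{-2\alpha}$. By the Cauchy–Schwarz inequality,
$$\mathbb E\big[d(v_i,v_j)^\lambda\big]=\mathbb E[V]\ \mathbb E_\bullet\big[d(v_i,v_j)^\lambda/V\big]\le C_\lambda k^{\lambda/2}.\qquad\blacksquare$$

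## References

[BBCK] J. Bertoin, T. Budd, N. Curien, I. Kortchemski, Martingales in self-similar growth-fragmentations and their connections with random planar maps, *Probab. Theory Related Fields* 172 (2018).

[BC] T. Budd, N. Curien, Geometry of infinite planar maps with high degrees, *Electron. J. Probab.* 22 (2017).

[BCR] J. Bertoin, N. Curien, A. Riera, Self-similar Markov trees and scaling limits, arXiv:2407.07888.

[BGT] N. Bingham, C. Goldie, J. Teugels, *Regular Variation*, Cambridge University Press, 1987.

[BM] J. Bettinelli, G. Miermont, Compact Brownian surfaces I. Brownian disks, *Probab. Theory Related Fields* 167 (2017).

[CMR] N. Curien, G. Miermont, A. Riera, The scaling limit of planar maps with large faces, arXiv:2501.18566.

[Cur] N. Curien, *Peeling Random Planar Maps*, Lecture Notes in Mathematics 2335, Springer, 2023.

[DMMY] I. Đanković, M. Markering, J. Miller, Y. Yuan, The scaling limit of random walk and the intrinsic metric on planar critical percolation, arXiv:2604.14122.

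[GM] E. Gwynne, J. Miller, Local metrics of the Gaussian free field, *Ann. Inst. Fourier* 70 (2020).

[Kam] E. Kammerer, Scaling limit of first passage percolation geodesics on planar maps, arXiv:2412.02666.

[KKMT] E. Kammerer, K. Kavvadias, J. Miller, Y. Tian, The conformally invariant metric on CLE₄, I–III, arXiv:2609.04138, 2609.04139, 2609.04140.

[LGM] J.-F. Le Gall, G. Miermont, Scaling limits of random planar maps with large faces, *Ann. Probab.* 39 (2011).

[MS] J. Miller, S. Sheffield, Liouville quantum gravity and the Brownian map, I–III, *Invent. Math.* 219 (2020); *Ann. Probab.* 49 (2021); *Probab. Theory Related Fields* 179 (2021).

[MSW] J. Miller, S. Sheffield, W. Werner, Non-simple conformal loop ensembles on Liouville quantum gravity and the law of CLE percolation interfaces, *Probab. Theory Related Fields* 181 (2021).

[MY] J. Miller, Y. Yuan, Existence and uniqueness of the conformally covariant geodesic metric on non-simple conformal loop ensemble gaskets, arXiv:2508.10470.

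[OAI] OpenAI, Canonical conformal limits of subcritical FK planar maps, preprint, 2026.

[She] S. Sheffield, Exploration trees and conformal loop ensembles, *Duke Math. J.* 147 (2009).

[Tal] M. Talagrand, Concentration of measure and isoperimetric inequalities in product spaces, *Publ. Math. IHÉS* 81 (1995).
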